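# Curvature constricts the fundamental gap only below a sharp thinness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how thin a geodesically convex domain must be before curvature can violate the fundamental gap conjecture. In any closed Riemannian manifold, every convex domain of diameter $D$ and inradius at least $AD^{3/2}$ satisfies $\lambda_2-\lambda_1>3\pi^2/D^2$, where $A$ depends only on the manifold. The exponent $3/2$ is optimal as soon as there is one tangent plane of negative curvature. For thinner domains, such a plane allows any finite increasing list of normalized gaps $D^2(\lambda_k-\lambda_1)$ to be attained exactly. The lower bound rests on a stability estimate for the Andrews–Clutterbuck theorem in terms of the covariance of the ground state.

## 1. Introduction

Let $\Omega$ be a geodesically convex domain with non-empty boundary in a Riemannian manifold $(M^n,g)$, $n\ge2$. We write $D$ for its diameter, $r$ for its inradius, and
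$$0<\lambda_1<\lambda_2\le\lambda_3\le\cdots$$
for its Dirichlet eigenvalues. The *fundamental gap* $\lambda_2-\lambda_1$ is the rate at which Brownian motion conditioned to remain in $\Omega$ forgets its starting point. Its study has been organized around the following statement [vdB, Yau, AB].

**Conjecture (Fundamental gap conjecture).** *For a convex potential $V$ on a bounded convex domain in $\mathbb R^n$, the operator $-\Delta+V$ satisfies*
$$\lambda_2-\lambda_1\ge 3\pi^2/D^2. \tag{1.1}$$

Andrews and Clutterbuck proved this in [AC]. For the Laplacian, (1.1) also holds on the round sphere [SWW, HWZ, DSW]. Under additional hypotheses there are gap estimates on positively curved surfaces [KNTW, KTW], in complex projective space [Xia, Cho], and for horoconvex domains in hyperbolic space [KT, DENW].

Negative curvature behaves differently. Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler [BCN+] found convex domains in $\mathbb H^n$ for which $D^2(\lambda_2-\lambda_1)$ is arbitrarily small. Khan and Nguyen [KN] showed that one tangent plane of negative curvature suffices for this. Their domains are extremely thin, which leaves open how much of the conjecture survives in a general manifold. We show that it holds in every closed manifold down to a precise degree of thinness.

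**Theorem 1.** *Let $(M^n,g)$ be a closed Riemannian manifold. There are constants $A,c>0$, depending only on $(M,g)$, such that every geodesically convex domain with $r\ge AD^{3/2}$ satisfies*
$$\lambda_2-\lambda_1\ \ge\ \frac{3\pi^2}{D^2}+c\,\frac{r^2}{D^4}.$$

There is no sign condition on the curvature and no assumption on the boundary beyond convexity. Since $r\le D$, the hypothesis forces $D$ to be small. The next theorem shows that the hypothesis is sharp, and describes what happens far below the threshold.

**Theorem 2.** *Suppose that a Riemannian manifold has a tangent plane of negative sectional curvature.*

1. *There is $c>0$ such that, for every small $D$, some geodesically convex domain of diameter $D$ and inradius at least $cD^{3/2}$ has $\lambda_2-\lambda_1<3\pi^2/D^2$.*
2. *Let $0<g_1<\dots<g_N$ be arbitrary. For every small $D$, some geodesically convex domain of diameter $D$ has $\lambda_{k+1}-\lambda_1=g_k/D^2$ for $1\le k\le N$.*

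The case $N=1$ of part 2 contains the mixed curvature theorem of [KN].

The main idea behind Theorem 1 is that (1.1) has enough room in Euclidean space to absorb the curvature. The room must be measured by the ground state, and not by the shape of the domain.

**Theorem 3.** *Let $\Omega\subset\mathbb R^n$ be a bounded convex domain, $V$ a bounded convex potential, and $u_1$ the normalized ground state of $-\Delta+V$. Let $\sigma^2$ be the second largest eigenvalue of the covariance matrix of $u_1^2\,dz$. Then, for some $c_n>0$,*
$$\lambda_2-\lambda_1\ \ge\ \frac{3\pi^2}{D^2}+c_n\frac{\sigma^2}{D^4}.$$

The closest earlier result is due to Amato, Bucur and Fragalà [ABF]. For $V=0$ they obtained the remainder $c_n\,\mathrm{width}^6/D^8$ and left open whether the power $6$ is optimal. They also observed that no remainder in terms of the width can hold for all convex potentials. When $V=0$, the uncertainty principle gives
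$$\sigma\ge \tfrac12\lambda_1^{-1/2}\ge c_n r. \tag{1.2}$$
So Theorem 3 lowers the power to $2$, which thin boxes show to be optimal. For $n\ge3$, our proof of Theorem 1 needs $\sigma$ itself, which can be much larger than $r$.

Theorem 3 is proved by compactness. Thus our constants are not explicit, and we do not identify the critical value of $A$.

## 2. An overview of the paper

### 2.1. Above the threshold

The exponent comes from two competing terms. On a domain of diameter $D$, the metric is Euclidean up to a relative error $D^2$. This moves eigenvalues of size $r^{-2}$ by $D^2/r^2$. Theorem 3 gains $r^2/D^4$, and the two terms balance when $r=D^{3/2}$.

This count is incomplete, because a geodesically convex domain need not be convex in coordinates. Correcting it costs $D^2\tau/r^3$, where $\tau\ge r$ measures the spread of the eigenfunctions around a geodesic. In Section 4 we show that $\tau\le C\sigma$, so that Theorem 3 pays for this error as well.

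Theorem 3 is proved in Sections 5 to 7. A nearly extremal ground state collapses to a segment. As in [KN], we then integrate $u_1^2$ over cross-slices, and we show that the resulting one-dimensional problem is accurate to order $o(\sigma^2)$.

The diameter bound forces one end of the domain to be rounded, so a piece of length comparable to $\sigma^2$ can be cut off at little cost. The Brunn–Minkowski inequality transfers this shortening to a slab in the middle of the domain. There it contradicts a one-dimensional stability estimate, which is proved in Appendix A.

### 2.2. Below the threshold

The domains of Theorem 2 are tubes with elliptical cross-slices. As in [KN], they are narrowest in a direction of negative curvature. Their convexity is strict, so the radius in that direction can be perturbed freely. In Section 8 we use this freedom to produce an arbitrary effective potential along the tube.

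## 3. Fermi coordinates and background estimates

### 3.1. The metric

Fix a short geodesic, called the *axis*, and a parallel orthonormal frame $e_2,\dots,e_n$ normal to it. Let $(x,y)$ be the associated Fermi coordinates, with $x$ the arc length along the axis. The standard expansion of the metric [KN, Section 3 and Appendix A] gives
$$|g_{ij}-\delta_{ij}|\le C|y|^2,\qquad |\Gamma_{ij}^k|\le C|y|. \tag{3.1}$$
Suppose that the $e_i$ diagonalize the Jacobi operator at $x=0$, with eigenvalues $\kappa_i$. Then geodesics satisfy
$$\ddot x=O(|y|)(\dot x^2+|\dot y|^2),\qquad \ddot y_i=-\kappa_iy_i\dot x^2+O(|y|)\big((|x|+|y|)\dot x^2+|\dot x||\dot y|+|\dot y|^2\big). \tag{3.2}$$

### 3.2. Ground states in Euclidean space

Let $\Omega\subset\mathbb R^n$ be convex with diameter at most $\pi$, and put $\mu=u_1^2\,dz$. Division by $u_1$ identifies $-\Delta+V-\lambda_1$ with the form $\int|\nabla F|^2d\mu$. Hence the gap is the first non-zero Neumann eigenvalue $\gamma(\mu)$ of this form, with eigenfunction $u_2/u_1$.

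We call a probability density $f=e^{-2v}$ *admissible* if it is smooth and positive on an open convex set of diameter at most $\pi$, vanishes elsewhere, and satisfies
$$\Big\langle\nabla v(z')-\nabla v(z),\frac{z'-z}{|z'-z|}\Big\rangle\ge2\tan\frac{|z'-z|}{2}.$$
Integrating along a segment, this gives
$$f(z+\xi)f(z-\xi)\le\Big(\frac{\cos|\xi|}{\cos\theta|\xi|}\Big)^4f(z+\theta\xi)f(z-\theta\xi),\qquad 0\le\theta\le1. \tag{3.3}$$
The factor decreases with $|\xi|$. We may therefore replace $|\xi|$ in it by the absolute value of any one coordinate of $\xi$.

We use the following known results.

- **(F1)** If $\Omega$ is smooth and strictly convex, and $V$ is smooth and convex, then $u_1^2$ is admissible [AC, Theorem 1.5].
- **(F2)** If non-negative functions satisfy $f_1(z+\xi)f_2(z-\xi)\le f_3(z+\theta\xi)f_4(z-\theta\xi)$ for all $z,\xi$ and one $\theta\in[0,1]$, then $\int f_1\int f_2\le\int f_3\int f_4$ [CM, Theorem 1.6]. For $\theta=0$ and $f_3=f_4$, this is the Prékopa–Leindler inequality. In its equality case, $f_1$ and $f_2$ are multiples of opposite translates of $f_3$ [Du].
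- **(F3)** For convex $V$, we have $\lambda_1((1-\theta)K_0+\theta K_1)\le(1-\theta)\lambda_1(K_0)+\theta\lambda_1(K_1)$ [BL, Section 6].
- **(F4)** Let $\nu$ be a log-concave probability measure whose support has diameter at most $\pi$. If $F$ is a combination of Neumann eigenfunctions with eigenvalues at most $\Lambda$, then $\|F\|_\infty\le e^{\Lambda+\pi^2/4}\|F\|_{L^2(\nu)}$. This follows by integrating in $z'$ the Harnack inequality $(P_1G)^2(z)\le e^{|z-z'|^2/2}P_1(G^2)(z')$ for the heat semigroup of $\nu$ [Wa, Li].
- **(F5)** The Poincaré constant of a log-concave probability measure is at most a constant times its second moment [KLS, Bo].
- **(F6)** Centered log-concave densities with covariance bounded above and below obey a uniform bound $f\le Ce^{-c|z|}$ and form a compact family. Convergence holds in $L^1$ and locally uniformly in the interior of the limiting support. Moreover $\limsup f_j(z_j)\le f(z)$ when $z_j\to z$, for the upper semicontinuous version of the limit. See [CS].

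By (3.3) and (F2), a one-dimensional marginal $\rho$ of $u_1^2$ also satisfies (3.3). In the setting of (F1) it is smooth, and differentiating at $\theta=1$ shows that it is admissible.

**Proposition 4.** *Let $\rho$ be an admissible density on an interval, and let $s$ be the zero of its first non-constant Neumann eigenfunction. Then $\gamma(\rho)\ge3$. For each $X\in[1,\pi/2)$ there are $\delta_0,C>0$ such that the following hold whenever $\gamma(\rho)\le3+\delta$ and $0<\delta\le\delta_0$.*

1. *The interval contains $[s-X,s+X]$, and $|\rho'/(2\rho)+\tan(x-s)|\le C\sqrt\delta$ there.*
2. *For $\frac12\le h\le\frac\pi4$, the first Dirichlet eigenvalue $\Lambda_\rho(h)$ of $\int F'^2\rho$ in $L^2(\rho)$ on $(s-h,s+h)$ satisfies*
$$\Lambda_\rho(h)\ge\frac{\pi^2}{4h^2}-1-C\delta.$$

The bound $\gamma(\rho)\ge3$ is known [AC, ABF]. What we need is that the loss in part 2 is linear in $\delta$. Since $\rho$ is unimodal on an interval of length at most $\pi$, part 1 also shows that $\rho(s+\cdot)\to\frac2\pi\cos^2$ as $\gamma(\rho)\to3$, in $L^1$ and locally uniformly on $(-\pi/2,\pi/2)$.

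## 4. Proof of Theorem 1

In this section we deduce Theorem 1 from Theorem 3. Constants depend on $(M,g)$ but not on $A$, which will be large. The hypothesis gives $D\le A^{-2}$. We may assume that $\lambda_2-\lambda_1\le(3\pi^2+1)/D^2$, and then $\lambda_2\le C/r^2$.

### 4.1. The domains

Let $u_1,u_2$ be orthonormal eigenfunctions, extended by zero, and put $U=u_1^2+u_2^2$. Among geodesics of length $6D$ with midpoint in $\overline\Omega$, choose the axis to minimize
$$m^2=\int\operatorname{dist}(\cdot,\text{axis})^2\,U.$$
In its Fermi coordinates, $\Omega\subset\{|x|\le2D,\ |y|\le D\}$. Put
$$\tau=\max(r,m)\le 2D,\qquad \mathcal E=D^2\tau/r^3.$$
The hypothesis $r\ge AD^{3/2}$ implies
$$\mathcal E\le A^{-4}\tau^2/D^4,\qquad D^2\mathcal E\le 2A^{-3}D^{1/2}. \tag{4.1}$$

Let $d$ be the distance to $\partial\Omega$. If $z_0$ is a boundary point nearest to $z\in\Omega$, convexity puts $\Omega$ on one side of the exponential image of a hyperplane in $T_{z_0}M$. The distance to this hypersurface touches $d$ from above at $z$. Its Riemannian Hessian there is at most $Cr$, because the hypersurface is totally geodesic at $z_0$. By (3.1), its coordinate Hessian is at most $C(r+|y|)$.

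To compensate for this, consider
$$\phi=B\,(x^2+64D^2)\big(\tau+|y|^2/\tau\big).$$
On a vector $(\xi,\zeta)$, the coordinate Hessian of $\phi/B$ equals
$$2\big(\tau+|y|^2/\tau\big)\xi^2+8x\xi\,(y\cdot\zeta)/\tau+2(x^2+64D^2)|\zeta|^2/\tau.$$
The middle term has absolute value at most $|y|^2\xi^2/\tau+16x^2|\zeta|^2/\tau$. Hence the coordinate Hessian of $\phi$ is at least $\frac B2(\tau+|y|)$. Also $\phi\le CBD^4/\tau$ and $|\nabla\phi|\le CBD^3/\tau$ on $\Omega$.

Fix $B$ large, and then take $A$ large. Then $\phi\le r/10$, $|\nabla\phi|\le\frac12$, and $d-\phi$ is concave both along geodesics and along coordinate segments in $\Omega$. The set
$$\widehat\Omega=\{d>\phi\}$$
is therefore connected and locally convex in coordinates. By the Tietze–Nakajima theorem, it is a convex subset of $\mathbb R^n$. It contains a ball of radius $r/3$, and its Euclidean diameter is at most $(1+CD^2)D$. Let $\hat\lambda_i$ and $\hat u_i$ be its Euclidean eigenvalues and eigenfunctions.

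### 4.2. Comparing the eigenvalues

**Lemma 5.** *The cut-off $\chi=\min\{1,(d/\phi-1)_+\}$ satisfies*
$$\int|\nabla\chi|^2U\le C\mathcal E,\qquad \int_{\{\chi<1\}}U\le CD^2\mathcal E.$$

*Proof.* Put $U^*(z)=r^{-n}\int_{B(z,3r)}U$. The functions $|u_i|$ are subsolutions of $\Delta+Cr^{-2}$, and each nearest boundary point has an exterior ball of radius $r$. The mean value inequality and the usual boundary barrier give
$$U\le C(d/r)^2U^*.$$
Thus the second integral is at most $C(\sup\phi/r)^2\le CD^8/(\tau r)^2\le CD^2\mathcal E$.

The gradient of $\chi$ is supported in $\mathcal L=\{\phi\le d\le2\phi\}$, where it is at most $2/\phi$. Points of $\mathcal L$ lie within $C\phi$ of the boundary of the convex set $\widehat\Omega$. Since $\tau\ge r$, the function $\phi$ varies by a bounded factor on balls of radius $3r$. Hence $|\mathcal L\cap B(z,3r)|\le C\phi(z)r^{n-1}$, and Fubini's theorem gives
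$$\int|\nabla\chi|^2U\le\frac C{r^2}\int_{\mathcal L}U^*\le\frac C{r^3}\int\phi\,U\le\frac{CD^2}{r^3}\Big(\tau+\frac{m^2}\tau\Big)\le C\mathcal E.\qquad\square$$

For a unit vector $F=c_1u_1+c_2u_2$, we have
$$\int|\nabla(\chi F)|^2=\lambda_2\int\chi^2F^2-(\lambda_2-\lambda_1)c_1\int\chi^2Fu_1+\int|\nabla\chi|^2F^2.$$
By Lemma 5, the Rayleigh quotient of $\chi F$ is at most $\lambda_2+C\mathcal E$. Likewise, that of $\chi u_1$ is at most $\lambda_1+C\mathcal E$. By (3.1), passing to the Euclidean metric changes these quotients by $O(D^2/r^2)=O(\mathcal E)$. Together with domain monotonicity, this proves
$$|\hat\lambda_i-\lambda_i|\le C\mathcal E,\qquad i=1,2. \tag{4.2}$$

### 4.3. Comparing the spreads

Let $\sigma$ be the quantity of Theorem 3 for $\widehat\Omega$.

**Lemma 6.** *If $A$ is large, then $\tau\le C\sigma$.*

*Proof.* By (1.2), $r\le C\sigma$, so it remains to bound $m$. Let $f_1,f_2$ be obtained from $\chi u_1,\chi u_2$ by Euclidean Gram–Schmidt orthonormalization. Their energies sum to at most $\hat\lambda_1+\hat\lambda_2+C\mathcal E$. The numbers $a_k=\sum_i\langle f_i,\hat u_k\rangle^2$ lie in $[0,1]$ and sum to $2$, so
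$$(\hat\lambda_2-\hat\lambda_1)(1-a_1)+\sum_{k\ge3}(\hat\lambda_k-\hat\lambda_2)a_k\le C\mathcal E.$$
Let $\Pi$ be the spectral projection onto eigenvalues below $\hat\lambda_2+D^{-2}$. The last inequality gives $\|f_i-\Pi f_i\|_2^2\le CD^2\mathcal E$. Since $\hat\lambda_2-\hat\lambda_1\le C/D^2$, (F4) gives $|\Pi f_i|\le C\hat u_1$ after scaling.

Take the line through the barycenter of $\hat u_1^2$ in the direction of largest variance. The mean square distance to this line under $\hat u_1^2$ is at most $(n-1)\sigma^2$. By (3.1), the geodesic tangent to it at the barycenter stays within $CD^3$ of it. We use this geodesic as a competitor for the axis. Since $U\le C(f_1^2+f_2^2)$ where $\chi=1$, Lemma 5 and (4.1) give
$$m^2\le C\sigma^2+CD^6+CD^4\mathcal E\le C\sigma^2+CA^{-4}\tau^2.$$
The last term is absorbed when $A$ is large. $\square$

Theorem 3, (4.2) and Lemma 6 now yield
$$\lambda_2-\lambda_1\ge\frac{3\pi^2}{D^2}+c\frac{\tau^2}{D^4}-C\mathcal E-C.$$
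By (4.1) and the bound $\tau^2/D^4\ge A^2/D$, the last two terms are absorbed by the second when $A$ is large. Since $\tau\ge r$, Theorem 1 follows. $\square$

## 5. Nearly extremal ground states collapse to a segment

Suppose that Theorem 3 fails. By approximation and scaling, there is a sequence of smooth strictly convex domains of diameter $\pi$, with smooth convex potentials, for which
$$\delta:=\gamma(\mu)-3=o(\sigma^2).$$
We center each $\mu$, suppress the index, and pass to subsequences freely. Constants are uniform along the sequence. The eigenfunction $w=u_2/u_1$ is smooth up to the boundary [SWYY]. It has mean $0$ and norm $1$ in $L^2(\mu)$, and $|w|\le C$ by (F4).

**Lemma 7.** *The measures $\mu$ converge to a measure whose support is a non-degenerate segment. In particular, $\sigma\to0$ and the largest variance stays bounded below.*

*Proof.* We apply the localization theorem [Kl, Theorems 1.2 and 1.5] to Lebesgue measure on $\Omega$ and the function $wu_1^2$. It gives a $1$-Lipschitz function $G$ and a decomposition $\mu=\int\mu_N\,d\nu(N)$ into probability measures on points and segments, with $\int w\,d\mu_N=0$. On each segment, $G$ is an arc length parameter. The density of $\mu_N$ there is $u_1^2$ times a smooth log-concave function, so it is admissible.

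Put $m_N=\int w^2d\mu_N$, which vanishes when $N$ is a point. Then
$$m_N\le C,\qquad \int m_N\,d\nu=1,\qquad \int(\gamma(\mu_N)-3)\,m_N\,d\nu\le\delta.$$
Hence the segments with $\gamma(\mu_N)\le3+\sqrt\delta$ have $\nu$-measure at least $c$. By Proposition 4, their densities approach translates of $\frac2\pi\cos^2G$. The range of $G$ has length at most $\pi$. After centering this range at $0$, all these translations therefore tend to $0$.

Pass to limits $\mu_\infty$ and $G_\infty$. The measure $\mu_\infty$ is log-concave, and has a bounded density $f_\infty$ on the affine hull of its support. Let $k$ be the dimension of this hull. For small $t>0$, the sets
$$E_\pm=\operatorname{supp}\mu_\infty\cap\{\pm G_\infty\ge\pi/2-t\}$$
have mass at least $ct^3$. All distances between $E_-$ and $E_+$ lie in $[\pi-2t,\pi]$. In particular, $k\ge1$.

Apply (3.3) and the Prékopa–Leindler inequality to two small balls. Passing to the limit and then shrinking the balls, we get
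$$f_\infty(z)f_\infty(z')\le(\sup f_\infty)^2\cos^4(|z-z'|/2)$$
in the relative interior of the support. It follows that the $k$-dimensional volumes satisfy $|E_-||E_+|\ge ct^2$.

Suppose that $k\ge2$. Each of $E_\pm$ lies in a spherical shell of thickness $2t$ about any point of the other, so $|E_\pm|\le Ct$. If $\operatorname{diam}E_-\le\sqrt t$, then $|E_-|\le Ct^{3/2}$. Otherwise, choose $z_1,z_2\in E_-$ more than $\sqrt t$ apart. Then $E_+$ lies within $C\sqrt t$ of their bisecting hyperplane. This hyperplane is at distance at most $\pi/2$ from $z_1$, so it meets the shell about $z_1$ uniformly transversally, and $|E_+|\le Ct^{3/2}$.

In either case $|E_-||E_+|\le Ct^{5/2}$, which is impossible for small $t$. Thus $k=1$. $\square$

## 6. Analyzing the cross-slices

Choose orthonormal coordinates $(x,y_2,\dots,y_n)$ diagonalizing the covariance of $\mu$, with variances $\sigma_1^2\ge\sigma_2^2=\sigma^2\ge\dots\ge\sigma_n^2$. Put $\eta_i=y_i/\sigma_i$, and let $f=e^{-W}$ be the density of $\mu$ in the variables $(x,\eta)$. By Lemma 7 and (F6), $f\le Ce^{-c|\eta|}$.

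Let $\rho$ be the $x$-marginal, supported on $[x_-,x_+]$. Our aim is to compare $\mu$ with $\rho$ to precision $o(\sigma^2)$. The argument is a two-scale decomposition in the spirit of [OR].

### 6.1. The motion of the slices

We write $\mathbb E_x$, $\operatorname{Var}_x$ and $\operatorname{Cov}_x$ for conditional averages on a slice. Put $\bar F(x)=\mathbb E_xF$ and $\Theta=1+|\log\rho|$. The bound on $f$ and (F5) give
$$\mathbb E_x|\eta|^4\le C\Theta^4,\qquad \operatorname{Var}_x\varphi\le C\Theta^2\,\mathbb E_x|\nabla_\eta\varphi|^2. \tag{6.1}$$
Note also that $|\nabla_\eta\varphi|\le\sigma|\nabla_y\varphi|$. Since $f$ vanishes on the boundary,
$$\bar F'=\mathbb E_x\partial_xF-\operatorname{Cov}_x(F,\partial_xW). \tag{6.2}$$
We measure the last term by
$$S(x)=\sup\big\{|\operatorname{Cov}_x(\varphi,\partial_xW)| : \varphi\text{ Lipschitz},\ \mathbb E_x|\nabla_\eta\varphi|^2\le1\big\}.$$

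Let $\ell=\ell(x)$ be the largest number such that $\rho\ge\rho(x)/2$ on $[x-\ell,x+\ell]$. By log-concavity, $\rho\le2\rho(x)$ on this interval. Also $\rho$ decays geometrically beyond an endpoint where it equals $\rho(x)/2$. Hence
$$\min\Big\{\int_{x_-}^x\rho,\ \int_x^{x_+}\rho\Big\}\le3\,\ell(x)\rho(x). \tag{6.3}$$

**Lemma 8.** *Every Lipschitz function $\varphi$ on a slice satisfies*
$$|\mathbb E_x[\varphi\,\partial_xW]|\le\frac C\ell\,\mathbb E_x\big[\Theta|\varphi|+(\Theta+|\eta|)|\nabla_\eta\varphi|\big]. \tag{6.4}$$
*Consequently $S\le C\Theta^2/\ell$.*

*Proof.* Since $\int\sqrt f\,d\eta\le C$, the maximum of $f(x\pm\ell,\cdot)$ is at least $c\rho(x)^2$. It is therefore attained at a point $\eta_\pm$ with $|\eta_\pm|\le C\Theta$ and $W(x\pm\ell,\eta_\pm)\le C\Theta$. As $W$ is convex and bounded below,
$$\pm\ell\,\partial_xW\le C\Theta+(\eta-\eta_\pm)\cdot\nabla_\eta W.$$
Multiply one of these inequalities by the positive part of $\varphi$ and the other by its negative part. Integration by parts on the slice gives (6.4). The bound on $S$ follows from (6.1), applied to $\varphi$ of mean zero. $\square$

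### 6.2. A first comparison with the marginal

Norms in this section are taken in $L^2(\mu)$. For any function $J(x)$, (6.2) gives
$$\int\bar F'J\le\Big(\int\frac{J^2}\rho\Big)^{1/2}\|\partial_xF\|+\sigma\Big(\int\frac{J^2S^2}\rho\Big)^{1/2}\|\nabla_yF\|. \tag{6.5}$$

Take $F=w$ and $J(x)=\int_x^{x_+}\bar w\rho$. The left side is then $\|\bar w\|^2$, and the Poincaré inequality for $\rho$ gives $\int J^2/\rho\le1/\gamma(\rho)$. Since $\bar w$ is bounded and has mean zero, (6.3) gives $|J|\le C\ell\rho$. By Lemma 8,
$$J^2S^2/\rho\le C\Theta^4\rho\le C. \tag{6.6}$$

Next, $1-\|\bar w\|^2=\int\operatorname{Var}_x(w)\,\rho$. We use (6.1) where $\Theta\le\sigma^{-1/4}$. Elsewhere $\rho$ is exponentially small, and we use $|w|\le C$. Since $\|\nabla w\|\le C$, this gives
$$1-\|\bar w\|^2\le C\sigma^{3/2}\|\nabla_yw\|+o(\sigma^2).$$
Adding this to (6.5) and applying the Cauchy–Schwarz inequality, we find
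$$\frac1{\gamma(\mu)}\le\frac1{\gamma(\rho)}+2\sigma^2\int\frac{J^2S^2}\rho+o(\sigma^2). \tag{6.7}$$

By (6.6), the error is $O(\sigma^2)$, so $\gamma(\rho)\to3$. Proposition 4 shows that $\rho\to\frac2\pi\cos^2x$. The zero $s$ of its eigenfunction tends to $0$, because $\mu$ is centered.

### 6.3. The slices are asymptotically at rest

**Lemma 9.** *For every $X<\pi/2$, the functions $S$ are uniformly bounded on $[-X,X]$ and tend to $0$ in measure there.*

*Proof.* On $[-X,X]$ we have $\Theta\le C$ and $\ell\ge c$, so boundedness follows from Lemma 8.

We first identify the limit $f_*$ of $f$. It satisfies (3.3), with $|\xi|$ replaced by the absolute value of the $x$-component of $\xi$, and its marginal is $\frac2\pi\cos^2x$. Thus equality holds in the Prékopa–Leindler inequality for the slices at $t$, $-t$ and $0$. Writing $\psi=f_*(0,\cdot)$, (F2) gives vectors $\zeta(t)$ with
$$f_*(\pm t,\eta)=\cos^2t\ \psi(\eta\mp\zeta(t)).$$
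Apply (3.3) with center $(0,\eta)$ and $\xi=(t,\zeta(t))$. We obtain
$$\psi(\eta)^2\le\psi(\eta+b)\psi(\eta-b),\qquad b=\theta\zeta(t)-\zeta(\theta t).$$
After integration, the equality case of Cauchy–Schwarz forces $b=0$. So $\zeta$ is linear. It vanishes because $x$ and $\eta$ are uncorrelated, and therefore $f_*=\cos^2x\,\psi(\eta)$.

By convexity of $W$, we have $\partial_xf\to\partial_xf_*$ pointwise in the interior of the support of $f_*$. Since $f$ is unimodal in $x$, (F6) also gives
$$\limsup\iint|\partial_xf|=\limsup\ 2\int\max_xf\,d\eta\le2\int\psi=\iint|\partial_xf_*|.$$
By Scheffé's lemma, $\partial_xf\to\partial_xf_*$ in $L^1$. Consequently
$$R(x):=\mathbb E_x|\partial_xW-2\tan x|\longrightarrow0\quad\text{in }L^1(-X,X).$$

Now let $\mathbb E_x\varphi=0$ and $\mathbb E_x|\nabla_\eta\varphi|^2\le1$, so that $\mathbb E_x\varphi^2\le C$. Let $\varphi_K$ be the truncation of $\varphi$ at $\pm K$, where $K\ge1$. Its contribution to $\mathbb E_x[\varphi(\partial_xW-2\tan x)]$ is at most $KR(x)$.

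The difference $\varphi-\varphi_K$ vanishes outside a set of conditional probability at most $CK^{-2}$. By (6.4), (6.1) and Hölder's inequality, it contributes at most $CK^{-1/2}$. Thus $S\le KR+CK^{-1/2}$ for every $K\ge1$, which proves the lemma. $\square$

For $\frac12\le h\le\frac\pi4$, put
$$\Lambda_\mu(h)=\lambda_1\big(\Omega\cap\{|x-s|<h\}\big)-\lambda_1(\Omega).$$
This is the first Dirichlet eigenvalue of the form $\int|\nabla F|^2d\mu$ on the slab.

**Proposition 10.** *We have $\gamma(\rho)=3+o(\sigma^2)$ and, uniformly in $h$,*
$$\Lambda_\mu(h)\ge\frac{\pi^2}{4h^2}-1-o(\sigma^2).$$

*Proof.* By (6.6) and Lemma 9, the integral in (6.7) tends to $0$. This proves the first claim.

For the second, note that $\Lambda_\mu(h)\le\Lambda_\rho(h)\le C$. Let $F$ be a Lipschitz function supported in the slab, with $\|F\|=1$ and energy at most $\Lambda_\mu(h)+\sigma^3$. Solve $-(\rho H')'=\rho\bar F$ on $(s-h,s+h)$ with Dirichlet conditions, and put $J=\rho H'$ there. Then
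$$\int\bar F'J=\|\bar F\|^2,\qquad \int J^2/\rho\le1/\Lambda_\rho(h),\qquad |J|\le C.$$
By (6.1), $1-\|\bar F\|^2\le C\sigma^2\|\nabla_yF\|^2$. Arguing as for (6.7) and using Lemma 9, we get
$$1/\Lambda_\mu(h)\le1/\Lambda_\rho(h)+o(\sigma^2).$$
Part 2 of Proposition 4 and the first claim complete the proof. $\square$

## 7. Applying a cut-off function at one end

We now finish the proof of Theorem 3. Fix a small $\epsilon>0$ and put $t=\epsilon\sigma^2$. The constants $C$ below do not depend on $\epsilon$.

**Lemma 11.** *There are $\alpha<s<\beta$ with $\beta-\alpha\le\pi-t$ such that both*
$$K_0=\Omega\cap\{\alpha<x<s\}\qquad\text{and}\qquad K_1=\Omega\cap\{s<x<\beta\}$$
*have first eigenvalue at most $\lambda_1(\Omega)+\gamma(\rho)+C\sqrt\epsilon\,t$.*

*Proof.* Let $\varphi$ be the normalized eigenfunction of $\rho$. If $x_+-x_-\le\pi-t$, take $\alpha=x_-$ and $\beta=x_+$, and use the test function $u_1\varphi$ on each piece.

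Otherwise, the slices at $x_-+2t$ and $x_+-2t$ are at least $\pi-5t$ apart. Since the diameter is $\pi$, any points of these two slices satisfy $|y-y'|^2\le10\pi t$. Hence the $\eta_2$-coordinates of their midpoints lie in an interval of length $C\sqrt t/\sigma=C\sqrt\epsilon$. By (3.3), the Prékopa–Leindler inequality and the bound $f\le Ce^{-c|\eta|}$,
$$\sqrt{\rho(x_-+2t)\,\rho(x_+-2t)}\le C\sqrt\epsilon\,t^2.$$
After a reflection, we may assume that $\rho(x_-+2t)\le C\sqrt\epsilon\,t^2$. By unimodality, the same bound holds on $(x_-,x_-+2t)$.

Take $\alpha=x_-+t$ and $\beta=x_+$. Let $\chi(x)$ rise linearly from $0$ at $x_-+t$ to $1$ at $x_-+2t$, and be constant elsewhere. Then
$$\int_\alpha^s\big((\chi\varphi)'\big)^2\rho=\gamma(\rho)\int_\alpha^s\chi^2\varphi^2\rho+\int_\alpha^s\chi'^2\varphi^2\rho.$$
By (F4), $|\varphi|\le C$, so the last term is at most $C\sqrt\epsilon\,t$. Since $\varphi$ is bounded with mean $0$ and norm $1$, we also have $\int_\alpha^s\chi^2\varphi^2\rho\ge c$. Thus $u_1\chi\varphi$ gives the bound on $K_0$, and $u_1\varphi$ gives it on $K_1$. $\square$

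Put $l_0=s-\alpha$, $l_1=\beta-s$ and $\theta=l_0/(l_0+l_1)$. The set $(1-\theta)K_0+\theta K_1$ lies in $\Omega$, and on it
$$|x-s|<\frac{l_0l_1}{l_0+l_1}\le\frac{\pi-t}4=:h.$$
By (F3), Lemma 11 and the first claim of Proposition 10,
$$\Lambda_\mu(h)\le3+C\sqrt\epsilon\,t+o(\sigma^2).$$
The second claim of Proposition 10 gives
$$\Lambda_\mu(h)\ge\frac{4\pi^2}{(\pi-t)^2}-1-o(\sigma^2)\ge3+\frac{8t}\pi-o(\sigma^2).$$
Since $t=\epsilon\sigma^2$, these bounds are incompatible when $C\sqrt\epsilon<8/\pi$. This proves Theorem 3. $\square$

## 8. Any negative curvature realizes every list of gaps

We turn to Theorem 2. Choose Fermi coordinates as in (3.2), centered at a point $p$, with $\kappa_2<0$.

### 8.1. Building the domain

Put $a_2=1$ and $a_i=a$ for $i\ge3$. Let $\psi$ be the normalized Dirichlet ground state of $-\sum a_i^{-2}\partial_i^2$ on the unit ball of $\mathbb R^{n-1}$. Its eigenvalue is
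$$\Lambda=\sum_iE_i,\qquad E_i=a_i^{-2}\int(\partial_i\psi)^2.$$
We have $E_2\ge\pi^2/4$, and $\Lambda\to\pi^2/4$ as $a\to\infty$. So $\sum_{i\ge3}E_i\to0$.

Set $\beta_i=\kappa_i+1$ for $i\ge3$, and fix $a$ so large that $\kappa_2E_2+\sum_{i\ge3}\beta_iE_i<0$. We can then choose $\beta_2>\kappa_2$ so that
$$b=\sum_i\beta_iE_i$$
is negative, or so that it is zero.

For a smooth function $P$ on $[-1,1]$ and a thickness $\varepsilon$, define
$$r_2(x)=\varepsilon\Big(1-\frac{\beta_2x^2}2-\frac{\varepsilon^2}{2E_2D^2}P\Big(\frac xD\Big)\Big),\qquad r_i(x)=a\varepsilon\Big(1-\frac{\beta_ix^2}2\Big)\quad(i\ge3).$$
We use two regimes:

- **(I)** $b<0$, $P=0$ and $\varepsilon=\varepsilon_0D^{3/2}$, with $\varepsilon_0$ fixed.
- **(II)** $b=0$ and $\varepsilon=D^{5/2}$, with $P$ in a bounded subset of $C^2$.

In both regimes, $r_i'/r_i=O(D)$ and $r_i''/r_i=-\beta_i+O(D)$. Put $\eta_i=y_i/r_i(x)$, and let
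$$\Omega=B(p,D/2)\cap\{|\eta|<1\}.$$

At a point of a geodesic where $|\eta|=1$, we have $|\dot y|\le C\varepsilon(|\dot\eta|+|\dot x|)$. Differentiating $y_i=r_i\eta_i$ twice and using (3.2), we find
$$\frac12\frac{d^2}{dt^2}|\eta|^2=|\dot\eta|^2+\sum_i(\beta_i-\kappa_i)\eta_i^2\dot x^2+O(D)(|\dot\eta|^2+\dot x^2).$$
This is positive for small $D$, so no geodesic touches $\{|\eta|=1\}$ from inside. The ball is convex and $\Omega$ is connected, so moving the endpoints of a geodesic continuously shows that $\Omega$ is convex. Its diameter is $D$, and its inradius is comparable to $\varepsilon$.

### 8.2. The effective potential

The next lemma is a standard thin-domain reduction; compare [FS].

**Lemma 12.** *Let $\nu_k$ be the Dirichlet eigenvalues on $(-D/2,D/2)$ of*
$$-\frac{d^2}{dx^2}+\frac{b}{\varepsilon^2}x^2+\frac1{D^2}P\Big(\frac xD\Big).$$
*For fixed $k$ and small $D$,*
$$\lambda_k(\Omega)=\frac\Lambda{\varepsilon^2}+\nu_k+O\Big(1+\frac{D^4}{\varepsilon^2}+\frac{\varepsilon^2}{D^4}\Big).$$

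*Proof.* By (3.1), $\Omega$ lies between two tubes $\{|\eta|<1,\ |x|<L/2\}$ with $L=D\pm C\varepsilon^2/D$. This change of length moves $\nu_k$ by $O(\varepsilon^2/D^4)$, so it suffices to treat such a tube. Replacing $g$ by the Euclidean metric changes Rayleigh quotients by a factor $1+O(\varepsilon^2)$, and hence changes the eigenvalues by $O(1)$.

Write a function on the tube as $(\prod r_i)^{-1/2}G(x,\eta)$. Its norm is $\|G\|_2$, and its energy is
$$\int(\partial_xG)^2+\sum_i\int r_i^{-2}(\partial_iG)^2+O\big(D^2\|\partial_xG\|_2^2+\|\nabla_\eta G\|_2^2\big).$$
For fixed $x$, the transverse form equals $\varepsilon^{-2}(q_0+q_x)$, where $q_0[G]=\sum a_i^{-2}\int(\partial_iG)^2$. Expanding $r_i^{-2}$ gives
$$|q_x|\le CD^2q_0,\qquad q_x[\psi]=bx^2+\varepsilon^2D^{-2}P(x/D)+O(D^4).$$

Products $F(x)\psi(\eta)$ give the upper bound. For the lower bound, write $G=F(x)\psi+G^\perp$, with $G^\perp$ orthogonal to $\psi$ on each slice. The spectral gap of $q_0$ absorbs the cross term, so that
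$$(q_0+q_x)[G]\ge(\Lambda+q_x[\psi]-CD^4)F^2+(\Lambda+c)\|G^\perp\|_2^2.$$
Also $\|\partial_xG\|_2\ge\|F'\|_2$, and $\nu_k=O(D^{-2})$ is much smaller than $c\varepsilon^{-2}$. The min-max principle finishes the proof. $\square$

### 8.3. Sharpness of the threshold

In regime (I), first-order perturbation theory on the interval gives
$$\nu_2-\nu_1=\frac{3\pi^2}{D^2}+\frac{3b}{8\pi^2}\frac{D^2}{\varepsilon^2}+O\Big(\frac{D^6}{\varepsilon^4}\Big).$$
By Lemma 12,
$$\lambda_2-\lambda_1\le\frac{3\pi^2}{D^2}+\frac1D\Big(C\varepsilon_0^2-\frac{3|b|}{8\pi^2\varepsilon_0^2}\Big)+O_{\varepsilon_0}(1),$$
with $C$ independent of $\varepsilon_0$. Choose $\varepsilon_0$ so that the bracket is negative. Taking $D$ small proves part 1 of Theorem 2.

### 8.4. A final continuity argument

Let $\Phi(P)\in\mathbb R^N$ list the differences between the next $N$ Dirichlet eigenvalues of $-d^2/dx^2+P$ on $(-\frac12,\frac12)$ and the first one. In regime (II), Lemma 12 gives
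$$D^2(\lambda_{k+1}-\lambda_1)_{k=1}^N=\Phi(P)+O(D). \tag{8.1}$$

Any finite strictly increasing sequence begins the Dirichlet spectrum of some $L^2$ potential [PT, Chapter 6]. Moreover, $\Phi$ is an analytic submersion on $L^2$, because the squares of the eigenfunctions are linearly independent [PT, Chapter 2].

By density and the inverse function theorem, there is a continuous family of smooth potentials $P_q$ with $\Phi(P_q)=q$, for $q$ in a closed ball about $(g_1,\dots,g_N)$. We may take this family in a finite-dimensional affine space of smooth functions.

For fixed $D$, the left side of (8.1) is continuous in $q$. It converges uniformly to the identity as $D\to0$. By Brouwer's theorem, it takes the value $(g_1,\dots,g_N)$ for every small $D$. This way of passing from approximate to exact eigenvalues follows [CdV]. The proof of Theorem 2 is complete. $\square$

## Appendix A. The one-dimensional estimate

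We prove Proposition 4. The argument is a version of the two-point method of [AC] that keeps track of the terms normally discarded.

### A.1. Pairing the two sides of the nodal point

Translate so that $s=0$. Write $\gamma=\gamma(\rho)$ and $p=-\rho'/(2\rho)$, so that
$$p(b)-p(a)\ge2\tan\frac{b-a}2\quad(a<b),\qquad p'\ge1. \tag{A.1}$$
The eigenfunction $\varphi$ can be chosen with $\varphi'>0$, and $\rho\varphi'$ vanishes at both endpoints. The function $q=\gamma\varphi/\varphi'=-(\log\rho\varphi')'$ satisfies
$$q'=\gamma+q^2-2pq,\qquad q''=2(q-p)q'-2p'q.$$
Its integral diverges at both endpoints. If $q'\le0$ at some $x>0$, the second equation would keep $q'$ negative afterwards, contradicting this divergence. The same applies for $x<0$. Hence $q'>0$, and $q$ increases from $-\infty$ to $\infty$.

Let $2T\le\pi$ be the length of the interval. For $0\le t<T$, define $a=m-t$, $b=m+t$ and $k$, as functions of $t$, by
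$$q(b)=-q(a)=k.$$
Then $m(0)=k(0)=0$ and $|m'|<1$. Also $q'(b)=k'/(1+m')$ and $q'(a)=k'/(1-m')$. Put
$$e=p(b)-p(a)-2\tan t\ge0,\qquad H=\frac{k'}{1-m'^2}>0.$$
Adding and subtracting the equations for $q'(a)$ and $q'(b)$ gives
$$H=\gamma+k^2-2k\tan t-ke,\qquad k\,(p(a)+p(b))=m'H. \tag{A.2}$$
Thus $k'=\gamma+k^2-2k\tan t-E$, where $E=ke+Hm'^2\ge0$.

Set $Y=\exp(-\int_0^tk)$ and $Z=Y(3\sin t-k\cos t)$. Direct differentiation gives
$$Z'=(E+3-\gamma)\,Y\cos t,\qquad (Y/\cos^3t)'=Z/\cos^4t.$$
As $t\to T$, we have $Y\to0$, because $0<b'<2$ and $\int q$ diverges. Since $Z(0)=0$ and $Z\le3Y$, it follows that
$$\int_0^TEY\cos t\,dt\le(\gamma-3)\int_0^TY\cos t\,dt.$$
This proves $\gamma\ge3$. If $\gamma\le3+\delta$, it also gives $|Z|\le\delta$.

Fix $X'\in(X,\pi/2)$. For $t<\min(T,X')$, we now have $Y/\cos^3t=1+O(\delta)$. So $T>X'$ when $\delta$ is small, and
$$k=3\tan t+O(\delta)\ \text{ on }[0,X'],\qquad \int_0^{X'}E\le C\delta.$$
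By (A.2), $2-ke\le H\le C$, which implies $2m'^2\le E$. Also $k\ge t$ for $t\ge\delta^{1/4}$. We conclude that
$$\int_0^{X'}m'^2\le C\delta,\qquad |m|\le C\sqrt\delta,\qquad \int_{\delta^{1/4}}^{X'}t\,e\,dt\le C\delta. \tag{A.3}$$

### A.2. Proof of part 1

Put $\omega=p-\tan$. For $j\ge1$, let $t_j$ minimize $e$ on the interval $\{j\sqrt\delta\le t^2\le(j+1)\sqrt\delta\}$, as long as this interval lies in $[0,X']$. Write $a_j,b_j,e_j$ for the values at $t_j$. By (A.3),
$$\sum_je_j\le C\sqrt\delta,\qquad h_j:=b_{j+1}-b_j\le 2\sqrt\delta/t_j.$$

Apply (A.1) to a pair $(a_j,x)$ with $x>a_j$, and use the convexity of the tangent. This gives
$$p(x)-p(b_j)\ge(x-b_j)\sec^2t_j-e_j.$$
We use this at $x=b_{j+1}$, and then use the inequality with index $j+1$ at $x=b_j$. On the smallest interval containing $t_j,t_{j+1},b_j,b_{j+1}$, the function $\sec^2$ oscillates by at most $C\sqrt\delta$. Therefore
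$$|\omega(b_{j+1})-\omega(b_j)|\le e_j+e_{j+1}+C\sqrt\delta\,h_j.$$
The same argument applies to the points $a_j$. Moreover,
$$\omega(b)-\omega(a)=e+O(m^2). \tag{A.4}$$
Summing, we see that $\omega$ oscillates by at most $C\sqrt\delta$ on the set of all the $a_j$ and $b_j$.

Since $\omega'\ge-\tan^2x$, the function $\omega$ can decrease by at most $C\sqrt\delta$ across any interval between consecutive points of this set. Hence the oscillation bound extends to $[-X,X]$.

Finally, by (A.3) there is $t\in[\frac12,\frac34]$ with $e+m'^2\le C\delta$. At this $t$, (A.2) gives $|\omega(b)|\le C\sqrt\delta$. This proves part 1.

### A.3. Proof of part 2

Let $\Psi$ be odd, supported in $[-\pi/4,\pi/4]$, and $C$-Lipschitz. Substitute $x=b(t)$ for $x>0$ and $x=a(t)$ for $x<0$. By part 1 and (A.3),
$$\int\Psi\omega\,dx=\int_0^1\Psi(t)\big(\omega(b)-\omega(a)\big)\,dt+O(\delta).$$
Note that $|\Psi(t)|\le Ct$. We use (A.3) and (A.4) for $t\ge\delta^{1/4}$, and part 1 for smaller $t$. The result is
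$$\Big|\int\Psi\omega\Big|\le C\delta. \tag{A.5}$$

Now let $F$ vanish at $\pm h$, and put $G=\sqrt\rho\,F$, normalized in $L^2(-h,h)$. Then
$$\int F'^2\rho=\int(G'+pG)^2\ge\int G'^2-1+2\int\omega\,(G'+G\tan x)\,G.$$
Write $G=c_0G_0+G_1$, where $G_0=h^{-1/2}\cos(\pi x/2h)$ and $G_1\perp G_0$. We have
$$\int G'^2\ge\frac{\pi^2}{4h^2}+\frac34\|G_1'\|_2^2.$$
In the term containing $\omega$, the part quadratic in $G_0$ is $O(\delta)$. This is (A.5) with $\Psi=(G_0'+G_0\tan x)G_0$, extended by zero. The remaining parts are $O(\sqrt\delta\,\|G_1'\|_2)$ by part 1. Completing the square gives
$$\int F'^2\rho\ge\frac{\pi^2}{4h^2}-1-C\delta.\qquad\square$$

## References

[AB] M. Ashbaugh and R. Benguria, Optimal lower bound for the gap between the first two eigenvalues of one-dimensional Schrödinger operators with symmetric single-well potentials, *Proc. Amer. Math. Soc.* 105 (1989).

[ABF] V. Amato, D. Bucur and I. Fragalà, The geometric size of the fundamental gap, arXiv:2407.01341.

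[AC] B. Andrews and J. Clutterbuck, Proof of the fundamental gap conjecture, *J. Amer. Math. Soc.* 24 (2011).

[BCN+] T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler, The vanishing of the fundamental gap of convex domains in $\mathbb H^n$, *Ann. Henri Poincaré* 23 (2022).

[BL] H. Brascamp and E. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

[Bo] S. Bobkov, Isoperimetric and analytic inequalities for log-concave probability measures, *Ann. Probab.* 27 (1999).

[CdV] Y. Colin de Verdière, Construction de laplaciens dont une partie finie du spectre est donnée, *Ann. Sci. École Norm. Sup.* 20 (1987).

[Cho] G. Cho, Log-concavity and fundamental gaps on complex projective domains, arXiv:2610.35431.

[CM] D. Cordero-Erausquin and B. Maurey, Some extensions of the Prékopa–Leindler inequality using Borell's stochastic approach, *Studia Math.* 238 (2017); arXiv:1512.05131.

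[CS] M. Cule and R. Samworth, Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density, *Electron. J. Stat.* 4 (2010).

[DENW] X. Dai, J. Ennis, X. H. Nguyen and G. Wei, A large-diameter fundamental-gap lower bound for horoconvex domains, arXiv:2606.12745.

[DSW] X. Dai, S. Seto and G. Wei, Fundamental gap estimate for convex domains on sphere: the case $n=2$, *Comm. Anal. Geom.* 29 (2021).

[Du] S. Dubuc, Critères de convexité et inégalités intégrales, *Ann. Inst. Fourier* 27 (1977).

[FS] L. Friedlander and M. Solomyak, On the spectrum of the Dirichlet Laplacian in a narrow strip, *Israel J. Math.* 170 (2009).

[HWZ] C. He, G. Wei and Q. S. Zhang, Fundamental gap of convex domains in the spheres, *Amer. J. Math.* 142 (2020).

[Kl] B. Klartag, Needle decompositions in Riemannian geometry, *Mem. Amer. Math. Soc.* 249 (2017); arXiv:1408.6322.

[KLS] R. Kannan, L. Lovász and M. Simonovits, Isoperimetric problems for convex bodies and a localization lemma, *Discrete Comput. Geom.* 13 (1995).

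[KN] G. Khan and X. H. Nguyen, Negative curvature constricts the fundamental gap of convex domains, arXiv:2211.06404.

[KNTW] G. Khan, X. H. Nguyen, M. Tuerkoen and G. Wei, Log-concavity and fundamental gaps on surfaces of positive curvature, arXiv:2211.06403.

[KT] G. Khan and M. Tuerkoen, Spectral gap estimates on conformally flat manifolds, arXiv:2404.15645.

[KTW] G. Khan, M. Tuerkoen and G. Wei, Modulus of concavity and fundamental gap estimates on surfaces, arXiv:2306.06053.

[Li] H. Li, Dimension-free Harnack inequalities on $\mathrm{RCD}(K,\infty)$ spaces, *J. Theoret. Probab.* 29 (2016).

[OR] F. Otto and M. Reznikoff, A new criterion for the logarithmic Sobolev inequality and two applications, *J. Funct. Anal.* 243 (2007).

[PT] J. Pöschel and E. Trubowitz, *Inverse Spectral Theory*, Academic Press, 1987.

[SWW] S. Seto, L. Wang and G. Wei, Sharp fundamental gap estimate on convex domains of sphere, *J. Differential Geom.* 112 (2019).

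[SWYY] I. Singer, B. Wong, S.-T. Yau and S. S.-T. Yau, An estimate of the gap of the first two eigenvalues in the Schrödinger operator, *Ann. Scuola Norm. Sup. Pisa* 12 (1985).

[vdB] M. van den Berg, On condensation in the free-boson gas and the spectrum of the Laplacian, *J. Statist. Phys.* 31 (1983).

[Wa] F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, *Probab. Theory Related Fields* 109 (1997).

[Xia] Y. Xia, Log-concavity of first Dirichlet eigenfunctions on $\mathbb{CP}^2$, arXiv:2609.22659.

[Yau] S.-T. Yau, *Nonlinear Analysis in Geometry*, L'Enseignement Mathématique, 1986.
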